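\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\R}{\mathbb R}
\title[The Lane--Emden conjecture on manifolds]{The Lane--Emden conjecture on manifolds\\ with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:} We prove that the Lane--Emden system has no positive solution below the critical hyperbola on any complete manifold with nonnegative Ricci curvature. This extends the Gidas--Spruck theorem to the system in the whole subcritical range, and gives a new proof of the Euclidean Lane--Emden conjecture. The result follows from a universal local bound under a lower Ricci bound. The main tool is a sharp pointwise inequality between a superharmonic function and the torsion functions of its superlevel sets, which replaces the Pohozaev identity. We also treat potential systems of every real order $2\le\sigma<n$, and show that critical solutions of finite energy exist only on Euclidean space.

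\medskip
\noindent\textbf{MSC Classification (2020):} Primary 35B53, 58J05; Secondary 35J47, 31C12, 53C21.

\section{Introduction}

Let $M$ be a complete connected Riemannian manifold without boundary, of dimension $n\ge3$. For $p,q>0$ we consider the Lane--Emden system
\begin{equation}\label{LE}
 -\Delta u=v^p,\qquad -\Delta v=u^q
\end{equation}
and, for $2\le\sigma<n$, the potential system
\begin{equation}\label{PS}
 u=I_\sigma(v^p),\qquad v=I_\sigma(u^q),\qquad
 I_\sigma=\frac1{\Gamma(\sigma/2)}\int_0^\infty t^{\sigma/2-1}e^{t\Delta}\,dt .
\end{equation}
Solutions of \eqref{LE} are classical, so positive ones are smooth. Put
\[
 \gamma_\sigma=\frac1{p+1}+\frac1{q+1}-\frac{n-\sigma}{n}.
\]
When $pq>1$, put also
\[
 \alpha=\frac{\sigma(p+1)}{pq-1},\qquad \beta=\frac{\sigma(q+1)}{pq-1},\qquad
 \kappa=\alpha(q+1)=\beta(p+1),
\]
with $\sigma=2$ in the case of \eqref{LE}. Then $\gamma_\sigma=\sigma/n-\sigma/\kappa$, so the subcritical condition $\gamma_\sigma>0$ means $\kappa>n$.

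\begin{theorem}\label{thm:main}
If $\Ric\ge0$, $p,q>0$ and
\[
 \frac1{p+1}+\frac1{q+1}>\frac{n-2}{n},
\]
then \eqref{LE} has no positive solution on $M$.
\end{theorem}

Nothing is assumed about the solution at infinity, or about the volume growth, injectivity radius or sectional curvature of $M$. The range is optimal, because $\R^n$ carries positive radial solutions whenever $\gamma_2\le0$; see \cite{SZ98}. For $pq>1$ the theorem follows from a local estimate.

\begin{theorem}\label{thm:local}
Let $pq>1$, $\gamma_2>0$ and $K\ge0$. If $\Ric\ge-K$ in $B_R(o)$ and $(u,v)$ is a positive solution of \eqref{LE} in $B_R(o)$, then
\[
 u(o)^{1/\alpha}+v(o)^{1/\beta}\le C(n,p,q)\bigl(R^{-1}+\sqrt K\bigr).
\]
\end{theorem}

The term $\sqrt K$ is needed, since hyperbolic space carries positive subcritical solutions \cite{MS}.

Both theorems come from a fact of linear potential theory. For a bounded smooth open set $D\ne M$, the torsion function $\tau_D$ solves $-\Delta\tau_D=1$ in $D$ and vanishes outside $D$. For an arbitrary open set $A$, let $\tau_A=\sup_{D\Subset A}\tau_D\in[0,\infty]$. For a smooth function $w$ and a lower semicontinuous function $g\ge0$, define
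\begin{equation}\label{DT}
 \D w(x)=|\nabla w(x)|\,\bigl|\nabla\tau_{\{w>w(x)\}}(x)\bigr|,\qquad
 \T g(x)=\int_0^\infty\tau_{\{g>s\}}(x)\,ds .
\end{equation}
The second gradient in $\D w$ is taken from inside the superlevel set. We set $\D w=0$ at critical points of $w$.

\begin{theorem}\label{thm:torsion}
Let $\Ric\ge0$. Every smooth positive superharmonic function $u$ on $M$ satisfies
\begin{equation}\label{key}
 \D u+\T(-\Delta u)\le\frac{n-2}{n}\,u\qquad\text{at every point of }M.
\end{equation}
If equality holds at one point, then $M$ is isometric to $\R^n$.
\end{theorem}

The constant is sharp. If $u$ is the Newton potential of a radially decreasing function $g$ on $\R^n$, then $n\D u=-ru'$ and $n\T g=\int_r^\infty tg(t)\,dt$, and \eqref{key} is an identity.

The inequality can be iterated to higher orders, and its equality case applies on the critical hyperbola.

\begin{theorem}\label{thm:potential}
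Let $\Ric\ge0$, $2\le\sigma<n$ and $p,q>0$. Suppose that \eqref{PS} has a smooth positive solution on $M$. Then $\gamma_\sigma\le0$. If $\gamma_\sigma=0$ and $\int_Mu^{q+1}<\infty$, then $M$ is isometric to $\R^n$.
\end{theorem}

\begin{corollary}\label{cor:poly}
Let $\Ric\ge0$ and let $1\le k<n/2$ be an integer. Both conclusions of Theorem~\ref{thm:potential}, with $\sigma=2k$, hold for smooth positive solutions of
\[
 (-\Delta)^ku=v^p,\qquad(-\Delta)^kv=u^q
\]
such that $(-\Delta)^ju\ge0$ and $(-\Delta)^jv\ge0$ for $1\le j<k$.
\end{corollary}

In particular, a positive finite-energy solution of \eqref{LE} with $\gamma_2=0$ forces $M=\R^n$, and it is then a ground state by \cite{GHPY}. We do not remove the energy hypothesis in the critical case. Orders below two and unequal orders are also not treated.

\subsection{Earlier results and the present hypotheses}

For $M=\R^n$, Theorem~\ref{thm:main} is the Lane--Emden conjecture. Radial solutions were excluded in \cite{Mi,SZ96}. The conjecture was proved in dimension three in \cite{SZ96,PQS}, and in dimension four by Souplet~\cite{So}. An Obata-type argument of Li, Li and Wei~\cite{LLW} covers a further region in higher dimensions. The full conjecture was recently proved by OpenAI~\cite{OAI}. That method was extended to fractional orders by Mei and Wei~\cite{MW}, to polyharmonic systems by Le~\cite{Le}, and to the classification of all critical solutions by Guo, Hu, Peng and Yuan~\cite{GHPY}. Hu, Long and Zou~\cite{HLZ} extended it to Dini coefficients, general radial kernels and the Green kernel of $-\Delta+V$. Their Green theorem leaves variable principal parts open, and is the starting point of this paper.

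The method of \cite{OAI} is Euclidean in three respects. It uses the dilation field $x\cdot\nabla$, it slices superlevel sets by parallel lines, and it needs a principal kernel that depends only on distance. None of these is available under a Ricci bound. Nor does Theorem~\ref{thm:local} follow from the Euclidean theorem by blow-up, since rescaled manifolds may collapse or have non-Euclidean limits.

On manifolds with $\Ric\ge0$, Gidas and Spruck~\cite{GS} proved the case $p=q$, $u=v$ of Theorem~\ref{thm:main}; see \cite{HSW} for the quasilinear equation. Ma, Wu and Wu~\cite{MWW} treated the subcritical biharmonic equation, which corresponds to $p=1$. Critical rigidity for scalar equations of orders two and four is studied in \cite{CM,LWZ}. These proofs use differential identities adapted to a single unknown. We know of no earlier result on such manifolds that reaches the critical hyperbola for general $p$ and $q$.

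\subsection{Strategy of the proof and outline}

Suppose for a moment that $u,v$ solve \eqref{LE} and decay rapidly. For a bounded smooth set $A$, and for $A'=\{v>s\}$, Green's formula gives
\[
 \int_{\partial A}|\nabla\tau_A|=|A|,\qquad
 \int\tau_{A'}(-\Delta v)=\int(v-s)_+ .
\]
Integrating over the levels, we get
\[
 \int u^q\,\D u=\frac1{q+1}\int u^{q+1},\qquad
 \int u^q\,\T(v^p)=\frac1{p+1}\int v^{p+1}.
\]
Since $\int u^{q+1}=\int v^{p+1}$, multiplying \eqref{key} by $u^q$ gives $\gamma_2\le0$. When this computation is localized, the errors are a small multiple of the energy and terms of lower order. This is why no hypothesis at infinity is needed.

The idea of decomposing both sources into superlevel sets, and proving a geometric inequality for these sets, is taken from \cite{OAI}. Our inequality and its proof are different. We combine Hadamard's variation formula with the function $|\nabla\tau|^2+\frac2n\tau$ of Weinberger~\cite{We}, whose link with Ricci curvature goes back to Reilly~\cite{Re}. The essential point is that its square root is subharmonic. Torsion of level sets also appears in the rearrangement of Kohler-Jobin~\cite{KJ}. Monotonicity along level sets of harmonic functions under $\Ric\ge0$ was developed in \cite{Co,AFM}.

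Section~\ref{sec:prelim} collects preliminaries, and Section~\ref{sec:identity} proves a compactly supported form of \eqref{key}. Theorems~\ref{thm:main} and~\ref{thm:local} are proved in Section~\ref{sec:local}, Theorem~\ref{thm:torsion} in Section~\ref{sec:sharp}, and the remaining results in Section~\ref{sec:potential}. No Euclidean Liouville theorem for \eqref{LE} is used.

\section{Comparison estimates and torsion functions}\label{sec:prelim}

\subsection{Estimates on balls}

We write $|A|$ for volume, $\langle h\rangle_{x,r}$ for the mean of $h$ over $B_r(x)$, and $G_\Omega$ for the Dirichlet Green operator of $\Omega$. Call $B_r(y)$ \emph{controlled} if $B_{5r}(y)\ne M$ and $\Ric\ge-(5r)^{-2}$ in $B_{5r}(y)$. The first condition is automatic if $B_{5r}(y)$ carries a positive solution of \eqref{LE}, because $\int_M\Delta u=0$ on a compact manifold.

On controlled balls we use the following standard facts, with constants depending only on $n$.
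\begin{itemize}
\item Bishop--Gromov: $|B_\rho(y)|\ge c(\rho/r)^n|B_r(y)|$ for $\rho\le r$.
\item Cheng--Yau \cite{CY}: a positive harmonic function $h$ in $B_{2r}(y)$ satisfies $r|\nabla h|\le Ch$ in $B_r(y)$, and hence a Harnack inequality there.
\item Cheeger--Colding \cite[Theorem~6.33]{CC}: there is $\phi_r\in C_c^\infty(B_{2r}(y))$ with
\begin{equation}\label{cutoff}
 0\le\phi_r\le1,\qquad\phi_r=1\text{ on }B_r(y),\qquad
 r|\nabla\phi_r|+r^2|\Delta\phi_r|\le C.
\end{equation}
\item Laplacian comparison: on any ball contained in $B_{5r}(y)$ of radius at most $5r$, the distance $d$ from its center satisfies $d\,\Delta d\le2n$. Thus, weakly, $\Delta d^2\le4n+2$, and $\Delta d^{-2n}\ge2n\,d^{-2n-2}$ away from the center.
\end{itemize}

\begin{lemma}\label{lem:balls}
Let $B_r(y)$ be controlled. Then $\tau_{B_r(y)}\le Cr^2$. If $(u,v)$ is a positive solution of \eqref{LE} in $B_{5r}(y)$, its infima $u_*,v_*$ over $B_r(y)$ satisfy
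\begin{equation}\label{inf}
 u_*\ge cr^2v_*^p,\qquad v_*\ge cr^2u_*^q .
\end{equation}
For $pq>1$ it follows that $u_*\le Cr^{-\alpha}$ and $v_*\le Cr^{-\beta}$.
\end{lemma}

\begin{proof}
Let $d$ be the distance from a point at distance $2r$ from $y$. On $B_r(y)$ we have $r<d<3r$. For large $C$, the function $Cr^{2n+2}(r^{-2n}-d^{-2n})$ is therefore a nonnegative supersolution of the torsion equation. This proves the first bound.

Now let $d$ be the distance from $y$. Comparison with $v_*r^{2n}(d^{-2n}-(3r)^{-2n})$ in $B_{3r}\setminus B_r$ gives $v\ge cv_*$ in $B_{2r}$. Hence $u\ge cv_*^p(4r^2-d^2)$ in $B_{2r}$. This is the first inequality in \eqref{inf}, and the second is symmetric.
\end{proof}

\subsection{The operators $\T$ and $\D$}

Let $X_t$ be the diffusion generated by $\Delta$. Then $\tau_A(x)$ is its expected exit time from $A$. For lower semicontinuous $g:M\to[0,\infty]$, Tonelli's theorem gives
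\begin{equation}\label{Tprob}
 \T g(x)=\mathbb E^x\int_0^\infty\inf_{0\le t'\le t}g(X_{t'})\,dt,
\end{equation}
where the integrand is zero after a possible explosion. So $\T$ is monotone, positively homogeneous and superadditive, for integrals as well as for sums. Also
\begin{equation}\label{Tupper}
 \T g\le I_2g,\qquad\text{and}\qquad \T g\le G_\Omega g\quad\text{if $g=0$ outside $\Omega$}.
\end{equation}
By \eqref{DT}, the function $\T g$ is lower semicontinuous, and $g_j\uparrow g$ implies $\T g_j\uparrow\T g$.

Suppose that an open set $A$ is smooth near $x\in\partial A$. Exhaust $A$ by bounded smooth sets that agree with $A$ near $x$. The boundary Harnack and Schauder estimates leave two possibilities. Either $\tau_A$ is smooth up to $\partial A$ near $x$ and vanishes there, or $\tau_A=\infty$ in $A$ near $x$. In the second case put $|\nabla\tau_A(x)|=\infty$. In both cases
\begin{equation}\label{supD}
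 |\nabla\tau_A(x)|=\sup\bigl\{|\nabla\tau_D(x)|:\ D\subset A\text{ bounded and smooth},\ x\in\partial D\bigr\}.
\end{equation}

\begin{lemma}\label{lem:lsc}
Let smooth functions $w_j$ converge to a smooth function $w$ in $C^1_{\rm loc}$. For every $x$ there are points $x_j\to x$ with $\liminf\D w_j(x_j)\ge\D w(x)$. If the $w_j$ are Morse functions, the $x_j$ can be chosen noncritical.
\end{lemma}

\begin{proof}
We may assume $\nabla w(x)\ne0$. Take $D\subset\{w>w(x)\}$ as in \eqref{supD}. Push $\partial D\setminus\{x\}$ slightly inward. This changes $|\nabla\tau_D(x)|$ arbitrarily little, and makes $x$ the only minimum point of $w$ on $\overline D$. The minimum points $x_j$ of $w_j$ on $\overline D$ tend to $x$. For large $j$ they are noncritical, so they all lie on $\partial D$. Thus $D\subset\{w_j>w_j(x_j)\}$, and
\[
 \D w_j(x_j)\ge|\nabla w_j(x_j)|\,|\nabla\tau_D(x_j)|\longrightarrow|\nabla w(x)|\,|\nabla\tau_D(x)| .
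\]
A diagonal choice of $D$ finishes the proof.
\end{proof}

Finally, let $0\le w\in C_c^\infty(M)$ with $\supp w\ne M$. By Sard's theorem, $A=\{w>s\}$ is smooth for almost every $s>0$. For such $s$, the function $\tau_A$ is continuous and $\int\tau_A\Delta\eta=\int_{\partial A}\eta|\nabla\tau_A|-\int_A\eta$ for smooth $\eta$. Dominated convergence and the coarea formula show that $\T w$ is continuous and
\begin{equation}\label{LapT}
 \Delta\T w=\D w-w\qquad\text{in distributions}.
\end{equation}

\section{An identity along level sets}\label{sec:identity}

In this section $\Omega$ is a bounded open set with $\overline\Omega\ne M$, and $\Ric\ge-K$ in $\Omega$ for some $K\ge0$. We fix a function $\theta\in C^\infty(\Omega)$ and a constant $\Theta$ with
\begin{equation}\label{theta}
 1\le\theta\le\sqrt\Theta,\qquad \Delta\theta\ge K\theta+n|\nabla\theta|^2/\theta .
\end{equation}
The weight only compensates for negative curvature. When $K=0$ one can take $\theta=\Theta=1$.

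\subsection{The square root of Weinberger's function}

\begin{lemma}\label{lem:S}
Let $\tau$ be the torsion function of a smooth open set $A\Subset\Omega$, and put
\[
 S=\Bigl(|\nabla\tau|^2+\frac2n\tau\Bigr)^{1/2},\qquad E=\nabla^2\tau+\frac1n\operatorname{Id}.
\]
Then $S\Delta S\ge|E|^2/n-KS^2$ and $\Delta(\theta S)\ge0$ in $A$.
\end{lemma}

\begin{proof}
By Hopf's lemma, $S$ is positive and smooth on $\overline A$. Differentiation and Bochner's formula give
\[
 S\nabla S=E\nabla\tau,\qquad
 S\Delta S+|\nabla S|^2=|E|^2+\Ric(\nabla\tau,\nabla\tau).
\]
Since $E$ is trace free and $|\nabla\tau|\le S$, we have $|\nabla S|^2\le\frac{n-1}n|E|^2$. This proves the first inequality. Together with \eqref{theta}, it yields
\[
 \Delta(\theta S)\ge\frac{\theta|E|^2}{nS}-2|\nabla\theta||E|+\frac{nS|\nabla\theta|^2}{\theta}\ge0.\qedhere
\]
\end{proof}

\subsection{Regular levels}

Let $w$ be smooth. Consider an interval of regular values $s$ for which $A_s=\{w>s\}\Subset\Omega$, and write $\tau_s=\tau_{A_s}$. On the union of the corresponding level sets, define the smooth objects
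\[
 \omega=|\nabla w|,\qquad \nu=-\frac{\nabla w}{\omega},\qquad
 b(y)=|\nabla\tau_{w(y)}(y)|,\qquad m=\theta^2b\omega=\theta^2\D w .
\]
Let $H_s[\varphi]$ be the harmonic extension of $\varphi|_{\partial A_s}$ to $A_s$. Write $\Lambda\varphi=\partial_\nu H_s[\varphi]$ on $\partial A_s$. As $s$ increases, the boundary moves with velocity $-\nu/\omega$. Differentiating the boundary conditions gives Hadamard's formulas
\begin{equation}\label{had}
 \partial_s\tau_s=-H_s[b/\omega],\qquad
 \partial_sH_s[\varphi]=-H_s\bigl[\omega^{-1}(\partial_\nu-\Lambda)\varphi\bigr].
\end{equation}

\begin{lemma}\label{lem:identity}
Let $S$ be the function of Lemma~\ref{lem:S} for $A_s$, and put
\[
 Z_s=\bigl(H_s[b/\omega]\,H_s[m]\bigr)^{1/2}-\theta S .
\]
Then $-\Delta Z_s\ge\Delta(\theta S)\ge0$ in $A_s$, and $Z_s=0$ on $\partial A_s$. Moreover, on $\partial A_s$,
\begin{equation}\label{identity}
 (\partial_\nu-\Lambda)m=-\theta^2\Bigl(\frac{n-2}{n}\,\omega+b\,\Delta w\Bigr)+2\theta\omega|\nabla Z_s| .
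\end{equation}
\end{lemma}

\begin{proof}
The geometric mean of two positive harmonic functions is superharmonic. On $\partial A_s$ both terms of $Z_s$ equal $\theta b$. Hence $Z_s\ge0$ in $A_s$, and $\partial_\nu Z_s=-|\nabla Z_s|$ on $\partial A_s$.

Let $\mathsf H=\operatorname{div}\nu$ be the mean curvature. On $\partial A_s$ we have
\[
 \partial_\nu\omega=-\Delta w-\mathsf H\omega,\qquad
 \nabla\tau_s=-b\nu,\qquad
 \nabla^2\tau_s(\nu,\nu)=\mathsf Hb-1 .
\]
In differentiating $b$, both the point and the level vary. By \eqref{had},
\[
 \partial_\nu b=-\nabla^2\tau_s(\nu,\nu)+\omega\,\partial_\nu\partial_s\tau_s
 =1-\mathsf Hb-\omega\Lambda(b/\omega).
\]
Therefore
\[
 \partial_\nu m=2\theta b\omega\,\partial_\nu\theta
 +\theta^2\bigl[\omega-2\mathsf Hb\omega-\omega^2\Lambda(b/\omega)-b\Delta w\bigr].
\]
At the fixed level $s$, the relation $S\nabla S=E\nabla\tau_s$ gives $\partial_\nu S=\frac{n-1}n-\mathsf Hb$. Hence
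\[
 2\theta\omega\,\partial_\nu Z_s=\theta^2\omega^2\Lambda(b/\omega)+\Lambda m
 -2\theta b\omega\,\partial_\nu\theta-2\theta^2\omega\Bigl(\frac{n-1}{n}-\mathsf Hb\Bigr).
\]
Add the last two formulas. The terms containing $\mathsf H$, $\partial_\nu\theta$ and $\Lambda(b/\omega)$ cancel, and \eqref{identity} remains.
\end{proof}

The source term in \eqref{identity} will be matched by smooth minorants of $\T g$.

\begin{lemma}\label{lem:minorant}
Let $0\le g\in C_c(\Omega)$. Then $\T g$ is the pointwise supremum of a family of smooth functions $\zeta\ge0$, supported in $\supp g$, such that
\[
 (\partial_\nu-\Lambda)\zeta\ge-b\,g\qquad\text{on }\partial A_s
\]
for every $w$ and $s$ as above.
\end{lemma}

\begin{proof}
Take finite sums $\zeta=a\sum_{i\ge1}\psi(\tau_{D_i})$, where $a>0$ and $D_i\Subset\{g>ia\}$ are smooth. Here $\psi$ is smooth and convex, vanishes near zero, and satisfies $0\le\psi'\le1$. The supremum of these sums is $\T g$, and $a\sum_i\mathbf 1_{D_i}\le g$. It is enough to show that $\varphi=\psi(\tau_D)$ satisfies $(\partial_\nu-\Lambda)\varphi\ge-b\mathbf 1_D$.

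Since $\Delta\varphi\ge-1$, we have $\varphi-\tau_s\le H_s[\varphi]$ in $A_s$, with equality on the boundary. Thus $\partial_\nu\varphi+b\ge\Lambda\varphi$ on $\partial A_s$. At a point of $\partial A_s\setminus D$ we have $\partial_\nu\varphi=0$. Also $\Lambda\varphi\le0$ there, because $H_s[\varphi]$ is nonnegative and vanishes at that point.
\end{proof}

\subsection{Integration across the levels}

\begin{proposition}\label{prop:core}
Let $0\le w\in C_c^\infty(\Omega)$, and let $g\ge0$ be continuous with $\supp g\subset\{w>0\}$. Suppose that $-\Delta w\ge g-\mu w-c$ for constants $\mu,c\ge0$. Then
\begin{equation}\label{core}
 \D w+\T g\le\Theta\Bigl(\frac{n-2}{n}\,w+\mu\T w+c\,\tau_\Omega\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
The left side vanishes where $w=0$. Fix $x$ with $w(x)>0$ and a function $\zeta$ from Lemma~\ref{lem:minorant}. Fix $\delta>0$ such that $w>3\delta$ on $\{x\}\cup\supp g$.

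Let $\tilde w$ be a Morse function with $|\tilde w-w|<\delta/2$ on $M$, and close to $w$ in $C^2(\overline\Omega)$. The set $\{\tilde w\ge\delta\}$ is compact in $\Omega$, and we may assume that $-\Delta\tilde w\ge g-\mu\tilde w-c-\delta$ on it. Taylor's formula along geodesics gives $|\nabla w|^2\le2\|\nabla^2w\|_\infty w$. So we may also assume that
\begin{equation}\label{glaeser}
 |\nabla\tilde w|^2\le C\delta\qquad\text{on }\{\delta\le\tilde w\le2\delta\}.
\end{equation}
In this proof $C$ is independent of $\delta$ and $\tilde w$. The notation $A_s,\tau_s,b,\omega,m,Z_s$ now refers to $\tilde w$.

Fix a noncritical point $y$ with $\tilde w(y)>2\delta$. For $\delta\le s\le\tilde w(y)$ put
\[
 T_s=\inf\{t\ge0:\tilde w(X_t)\le s\},\qquad F(s)=\mathbb E^y\bigl[(m+\zeta)(X_{T_s})\bigr].
\]
Then $F(\tilde w(y))=m(y)+\zeta(y)$. At regular values $s<\tilde w(y)$ we have $F(s)=H_s[m+\zeta](y)$.

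\smallskip
\noindent\emph{Continuity at critical levels.}
Fix $s_0$. As $s\downarrow s_0$, we have $T_s\uparrow T_{s_0}$ by continuity of the paths. The finitely many critical points are polar, so $X_{T_{s_0}}$ is almost surely a regular point of $\tilde w$. From such a point the diffusion enters $\{\tilde w<s_0\}$ immediately. Hence $T_s\downarrow T_{s_0}$ almost surely as $s\uparrow s_0$.

It follows that $s\mapsto\tau_s$ is continuous at every noncritical starting point. The boundary Schauder estimates near regular points then show that $m$ is continuous off the critical set. It is also bounded on $\{\tilde w\ge\delta\}$. Indeed, at a regular point $z$ the superlevel set has an exterior ball of radius at least a fixed multiple of $\omega(z)$. Since $\tau_s\le\tau_\Omega$, the usual barrier bounds $b(z)$ by a fixed multiple of $1/\omega(z)$. By dominated convergence, $F$ is continuous.

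\smallskip
\noindent\emph{The differential inequality.}
Lemmas~\ref{lem:identity} and~\ref{lem:minorant} give, on a regular level,
\[
 (\partial_\nu-\Lambda)(m+\zeta)\ge
 -\Theta\Bigl(\frac{n-2}{n}\,\omega+(\mu s+c+\delta)b\Bigr)+2\omega|\nabla Z_s| .
\]
By \eqref{had}, for all but finitely many $s$,
\[
 F'(s)+2H_s\bigl[|\nabla Z_s|\bigr](y)\le
 \Theta\Bigl(\frac{n-2}{n}-(\mu s+c+\delta)\,\partial_s\tau_s(y)\Bigr).
\]
We integrate from $s_1\in(\delta,2\delta)$ to $\tilde w(y)$. Since $\tau_s\le\tau_{\{w>s-\delta/2\}}$,
\[
\begin{split}
 -\int_{s_1}^{\tilde w(y)}(\mu s+c+\delta)\,\partial_s\tau_s(y)\,ds
 &=(\mu s_1+c+\delta)\tau_{s_1}(y)+\mu\int_{s_1}^{\tilde w(y)}\tau_s(y)\,ds\\
 &\le c\,\tau_\Omega(y)+\mu\T w(y)+C\delta .
\end{split}
\]

\smallskip
\noindent\emph{The lowest levels.}
On $\partial A_{s_1}$ we have $\zeta=0$, and $m\le C\delta\,b/\omega$ by \eqref{glaeser}. Thus $F(s_1)\le-C\delta\,\partial_s\tau_{s_1}(y)$ at regular values. Averaging over $s_1\in(\delta,2\delta)$, we obtain
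\begin{equation}\label{remainder}
\begin{split}
 &\D\tilde w(y)+\zeta(y)+2\int_{2\delta}^{\tilde w(y)}H_s\bigl[|\nabla Z_s|\bigr](y)\,ds\\
 &\quad\le\Theta\Bigl(\frac{n-2}{n}\,\tilde w+\mu\T w+c\,\tau_\Omega\Bigr)(y)
 +C\bigl(\delta+\tau_{\{w>\delta/2\}}(y)-\tau_{\{w>3\delta\}}(y)\bigr).
\end{split}
\end{equation}
The right side is continuous in $y$ near $x$. Drop the integral, and let $\tilde w\to w$ and $y\to x$ as in Lemma~\ref{lem:lsc}. Then let $\delta\downarrow0$. The last two torsion functions have the same finite limit $\tau_{\{w>0\}}(x)$, so the error disappears. Taking the supremum over $\zeta$ proves \eqref{core}.
\end{proof}

\section{Localization and universal bounds}\label{sec:local}

\subsection{Two localized integral inequalities}

\begin{lemma}\label{lem:loc}
Let $k,L>0$, and let $w\ge0$ be smooth on $M$ with $\T(w^k)<\infty$. Let $\eta=\phi^2$ with $\phi\in C_c^\infty(M)$, and put $Q=4|\nabla\phi|^2+|\Delta\eta|$. Then
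\begin{equation}\label{loc}
 \int\eta\,w^k\,\D w\ge\frac1{k+1}\int\Bigl(\eta-\frac QL\Bigr)w^{k+1}
 -C_k\int\eta\,w\min\{w^k,L\T(w^k)\}.
\end{equation}
If $\Delta w\le0$ on $\supp\eta$, the same lower bound holds for $\int\eta\,\T(w^k)(-\Delta w)$.
\end{lemma}

\begin{proof}
For a regular value $s>0$, let $A_s=\{w>s\}$ and $\tau_s=\tau_{A_s}$, and put
\[
 \psi_s=\eta\,\frac{1-e^{-L\tau_s}}{L}.
\]
Then $0\le\psi_s\le\eta\tau_s$, and $-\partial_\nu\psi_s=\eta|\nabla\tau_s|$ on $\partial A_s$. In $A_s$,
\[
\begin{split}
 -\Delta\psi_s&=e^{-L\tau_s}\bigl(\eta+L\eta|\nabla\tau_s|^2-2\nabla\eta\cdot\nabla\tau_s\bigr)
 -\frac{1-e^{-L\tau_s}}{L}\Delta\eta\\
 &\ge\eta-\frac QL-\eta\min\{1,L\tau_s\}.
\end{split}
\]
The coarea formula and the divergence theorem give
\[
 \int\eta\,w^k\,\D w=\int_0^\infty\!\!\int_{A_s}s^k(-\Delta\psi_s)\,ds .
\]
Suppose $\Delta w\le0$ on $\supp\eta$. Both $\psi_s$ and $w-s$ vanish on $\partial A_s$, so
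\[
 \int\eta\,\T(w^k)(-\Delta w)\ge\int_0^\infty\!\!\int_{A_s}ks^{k-1}\psi_s(-\Delta w)\,ds
 =\int_0^\infty\!\!\int_{A_s}ks^{k-1}(w-s)(-\Delta\psi_s)\,ds .
\]
Each of the weights $s^k$ and $ks^{k-1}(w-s)$ has integral $w^{k+1}/(k+1)$ over $0<s<w$. Each is at most $C_kw\,ks^{k-1}$ there. Inserting the lower bound for $-\Delta\psi_s$ proves both statements.
\end{proof}

\subsection{Absorption}

From now until the end of the proof of Theorem~\ref{thm:local}, assume $pq>1$. Put $e=u^{q+1}+v^{p+1}$. Dividing distances by $r$ and replacing $(u,v)$ by $(r^\alpha u,r^\beta v)$ preserves \eqref{LE} and \eqref{PS}, and multiplies $e$ by $r^\kappa$.

Given a ball $B_r(x)$, make this rescaling and write $B_t=B_t(x)$. With $\eta=\phi_1^2$ from \eqref{cutoff}, put $E_u=\int\eta u^{q+1}$ and $E_v=\int\eta v^{p+1}$. We will prove estimates of the form
\begin{equation}\label{eps}
 \frac{E_u}{q+1}+\frac{E_v}{p+1}\le\frac{n-\sigma}{n}\min\{E_u,E_v\}
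 +\varepsilon\int_{B_3}e+C_\varepsilon|B_1| .
\end{equation}
The next lemma is a form of Simon's absorption argument \cite{Si}.

\begin{lemma}\label{lem:absorb}
Let $\gamma_\sigma>0$. There is $\varepsilon_0=\varepsilon_0(n,\sigma,p,q)>0$ with the following property. Let $B_R(o)\ne M$, and suppose that $\Ric\ge-R^{-2}$ and $e$ is bounded in $B_R(o)$. Assume that \eqref{eps} holds, with $\varepsilon=\varepsilon_0$ and one constant $C_{\varepsilon_0}$, whenever $d(o,x)+300r\le R$. Then
\[
 \langle e\rangle_{o,R/300}\le C(n,\sigma,p,q,C_{\varepsilon_0})\,R^{-\kappa}.
\]
\end{lemma}

\begin{proof}
Call such pairs $(x,r)$ admissible. Put $J(x,r)=r^\kappa\langle e\rangle_{x,r}$, and let $J^*<\infty$ be its supremum over admissible pairs. Because $\gamma_\sigma>0$, the first term on the right of \eqref{eps} is at most a fixed fraction, less than one, of the left side. Hence
\[
 J(x,r)\le C_1\varepsilon_0J(x,3r)+C,
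\]
where $C_1$ does not depend on $\varepsilon_0$. Cover an admissible ball $B_r(x)$ by at most $C(n)$ balls $B_{r/6}(x_i)$ with $x_i\in B_r(x)$. Each pair $(x_i,r/2)$ is admissible. By volume doubling,
\[
 J(x,r)\le C_2\max_iJ(x_i,r/6)\le C_1C_2\varepsilon_0J^*+C .
\]
With $\varepsilon_0=1/(2C_1C_2)$ we get $J^*\le C$.
\end{proof}

\subsection{The second-order system}

\begin{proposition}\label{prop:eps}
For every $\varepsilon>0$ there are $K_\varepsilon\in(0,300^{-2}]$ and $C_\varepsilon$, depending only on $\varepsilon,n,p,q$, with the following property. If $\Ric\ge-K_\varepsilon$ in $B_{300}$ and $(u,v)$ is a positive solution of \eqref{LE} there, then \eqref{eps} holds with $\sigma=2$.
\end{proposition}

\begin{proof}
It suffices to obtain $C\varepsilon$ in place of $\varepsilon$, for $\varepsilon<1$. All balls on which we use Section~\ref{sec:prelim} are controlled. Choose a smooth domain $B_{40}\subset\Omega\subset B_{41}$. By Lemma~\ref{lem:balls}, $\tau_\Omega\le C(n)$.

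\smallskip
\noindent\emph{The weight.}
Put $h=1+2(n-1)K\tau_\Omega$, where $K=K_\varepsilon$ is so small that $h\le1+\varepsilon$. Then $\Delta h\le-(n-1)Kh$. The function $\theta=((1+\varepsilon)/h)^{1/(n-1)}$ satisfies
\[
 \Delta\theta=-\frac{\theta\,\Delta h}{(n-1)h}+\frac{n|\nabla\theta|^2}{\theta}.
\]
So \eqref{theta} holds with $\Theta=1+\varepsilon$.

\smallskip
\noindent\emph{Truncation.}
Define
\[
 z=\phi_2v,\qquad g=\phi_4v^p\ge z^p,\qquad w_0=G_\Omega g,\qquad w=\phi_{16}w_0 .
\]
Then $0<w_0\le u$ in $\Omega$. For $y\in B_{32}\setminus B_{16}$, the function $w_0$ is harmonic in $B_2(y)$, and $\inf_{B_1(y)}u\le C$ by Lemma~\ref{lem:balls}. The Cheng--Yau estimate gives $w_0(y)+|\nabla w_0(y)|\le C$. Hence $-\Delta w\ge g-C$.

Similarly, $u-w_0$ is nonnegative and harmonic in $B_4$, so $0\le u-w\le C$ in $B_2$. In particular $u^{q+1}\le w^{q+1}+Cu^q$ there. By \eqref{Tupper} and the maximum principle, $\T(w^q)\le v$ and $\T(z^p)\le u$ in $\Omega$.

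\smallskip
\noindent\emph{The energy inequality.}
Proposition~\ref{prop:core} gives
\[
 \D w+\T(z^p)\le\Bigl(\frac{n-2}{n}+\varepsilon\Bigr)u+C\qquad\text{in }\Omega.
\]
Multiply by $\eta u^q$ and integrate. In $B_2$ we have $u^q\ge w^q$, $z=v$ and $u^q=-\Delta z$. Apply the first part of Lemma~\ref{lem:loc} to $w$ with $k=q$, and the second part to $z$ with $k=p$. Taking $L=1/\varepsilon$, we obtain
\[
 \frac{E_u}{q+1}+\frac{E_v}{p+1}\le\frac{n-2}{n}E_u
 +C\int_{B_2}\bigl(\varepsilon e+u^q+\varepsilon^{-1}uv\bigr).
\]
Since $pq>1$, we have $\frac1{p+1}+\frac1{q+1}<1$. Young's inequality therefore gives $u^q+\varepsilon^{-1}uv\le\varepsilon e+C_\varepsilon$. Exchanging the two equations gives the same estimate with $E_v$ on the right. This proves \eqref{eps}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Replace $R$ by $\min\{R/2,(K_{\varepsilon_0}/K)^{1/2}\}$ and rescale this radius to one. We must show that $W=u^{1/\alpha}+v^{1/\beta}$ satisfies $W(o)\le C$. Put $r_0=1/300$. Proposition~\ref{prop:eps} and Lemma~\ref{lem:absorb} give
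\begin{equation}\label{energy}
 \int_{B_{r_0}(o)}e\le C|B_{r_0}(o)| .
\end{equation}

We use a standard point selection, as in \cite{PQS}. Let $y$ maximize $(r_0-d(o,\cdot))W$ on $\overline{B_{r_0}(o)}$. If the maximum is at most $2$, we are done. Otherwise put $\rho=1/W(y)$. Then $B_\rho(y)\subset B_{r_0}(o)$, and $W\le2/\rho$ in $B_\rho(y)$. By symmetry we may assume $u(y)\ge(2\rho)^{-\alpha}$.

For $0<\delta<1/2$, Lemma~\ref{lem:balls} bounds the Green potential of $v^p$ in $B_{2\delta\rho}(y)$ by $C\delta^2\rho^{-\alpha}$. The difference between $u$ and this potential is nonnegative and harmonic. For a small fixed $\delta$, the Harnack inequality gives $u\ge c\rho^{-\alpha}$ in $B_{\delta\rho}(y)$. By \eqref{energy} and Bishop--Gromov, $\rho^{n-\kappa}\le C$. Since $\kappa>n$, we conclude that $W(o)\le W(y)=1/\rho\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $pq>1$, let $R\to\infty$ in Theorem~\ref{thm:local} with $K=0$. If $pq\le1$, then \eqref{inf} gives
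\[
 u(y)^{1-pq}\ge u_*^{1-pq}\ge cr^{2+2p}
\]
for every $r>0$, which is impossible.
\end{proof}

\section{The sharp inequality and its equality case}\label{sec:sharp}

In the rest of the paper $\Ric\ge0$. The remaining statements are trivial on compact manifolds, so we assume that $M$ is noncompact. Then every ball is controlled. By the Li--Yau heat kernel bounds \cite{LY}, the kernel of $I_\lambda$, $\lambda>0$, satisfies
\begin{equation}\label{kernel}
 K_\lambda(x,y)\asymp\int_{d(x,y)}^\infty\frac{t^{\lambda-1}\,dt}{|B_t(x)|},
 \qquad\text{so}\qquad
 I_\lambda h(x)\asymp\int_0^\infty t^{\lambda-1}\langle h\rangle_{x,t}\,dt
\end{equation}
for $h\ge0$. Nonnegative harmonic functions on $M$ are constant \cite{CY}. Exhaustion by Dirichlet domains therefore shows that a smooth nonnegative superharmonic function has the form
\begin{equation}\label{riesz}
 u=I_2(-\Delta u)+\inf_Mu .
\end{equation}

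\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
If $u$ is constant, \eqref{key} is strict. Subtracting $\inf u$ does not change the left side of \eqref{key}. So for both assertions we may assume $u=I_2g$, with $g=-\Delta u\not\equiv0$ and $\inf u=0$.

\smallskip
\noindent\emph{The inequality.}
Let $g_j\uparrow g$ be nonzero smooth compactly supported truncations, with $g_j=g$ on $B_j(o)$. Put $u_j=I_2g_j$. By \eqref{kernel}, $u_j$ tends to zero at infinity. For large $R$, the Cheng--Yau estimate and \eqref{cutoff} give
\[
 -\Delta(\phi_Ru_j)\ge g_j-CR^{-2}\sup_{M\setminus B_R(o)}u_j .
\]
Apply Proposition~\ref{prop:core} with $\Omega=B_{2R}(o)$, $\Theta=1$ and $\mu=0$, and recall that $\tau_\Omega\le CR^2$. For suitable $R_j\to\infty$, the functions $w_j=\phi_{R_j}u_j$ satisfy
\[
 w_j\le u,\qquad w_j\to u\ \text{ in }C^\infty_{\rm loc},\qquad
 \D w_j+\T g_j\le\frac{n-2}{n}\,w_j+\frac1j .
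\]
Lemma~\ref{lem:lsc} and the lower semicontinuity of $\T g_i$ give $\D u+\T g_i\le\frac{n-2}nu$ for each $i$. Letting $i\to\infty$ proves \eqref{key}.

\smallskip
\noindent\emph{Vanishing of the remainder.}
Suppose that equality holds at $x$. Repeat the argument, keeping the integral in \eqref{remainder}, and choose $j,\zeta,\delta,\tilde w,y$ diagonally. This gives Morse functions $\tilde w_j\to u$ in $C^\infty_{\rm loc}$, points $y_j\to x$ and numbers $\delta_j\to0$ such that
\begin{equation}\label{vanish}
 \int_{\delta_j}^{\tilde w_j(y_j)}H^j_s\bigl[|\nabla Z^j_s|\bigr](y_j)\,ds\longrightarrow0 .
\end{equation}
The superscript refers to $\tilde w_j$. After subtracting constants that tend to zero, we may assume $\tilde w_j\le u$.

By Sard's theorem and Fatou's lemma, almost every $s\in(0,u(x))$ has two properties. It is a regular value of $u$ and of every $\tilde w_j$, and the integrand in \eqref{vanish} has lower limit zero. Fix such an $s$, and let $A$ be the component of $\{u>s\}$ containing $x$. Its boundary is nonempty because $\inf u=0$. Since $\D u<\infty$ on $\partial A$, the function $\tau=\tau_A$ is finite. The sets $\{\tilde w_j>s\}$ lie in $\{u>s\}$ and eventually contain each compact subset of $A$. Hence $\tau^j_s\to\tau$ in $C^\infty_{\rm loc}(A)$.

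We claim that $\nabla^2\tau=-\frac1n\operatorname{Id}$ in $A$. Otherwise Lemmas~\ref{lem:S} and~\ref{lem:identity} give $-\Delta Z^j_s\ge c>0$ on a fixed ball $B\Subset A$, for all large $j$. Choose a bounded smooth domain $D\subset A$ which contains $x$ and $\overline B$, and whose boundary contains an open piece $\Sigma$ of $\partial A$. Since $s$ is regular, the implicit function theorem gives smooth deformations $(D_j,\Sigma_j)\to(D,\Sigma)$ with
\[
 D_j\subset\{\tilde w_j>s\},\qquad\Sigma_j\subset\{\tilde w_j=s\}.
\]
The maximum principle gives $Z^j_s\ge c\,G_{D_j}\mathbf 1_B$ in $D_j$. By Hopf's lemma, $|\nabla Z^j_s|$ is bounded below on $\Sigma_j$, uniformly in $j$. The harmonic measure of $\Sigma_j$ from $y_j$ in $\{\tilde w_j>s\}$ is at least that in $D_j$, which is also bounded below. This contradicts the choice of $s$ and proves the claim.

\smallskip
\noindent\emph{Flatness.}
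The function $S$ is now constant on $A$. Along unit speed geodesics in $A$ we have $\tau''=-1/n$, and a geodesic can leave $A$ only where $\tau=0$. Follow the geodesic from $x$ in the direction of $\nabla\tau(x)$ for time $n|\nabla\tau(x)|$. It ends at a point $x_0\in A$ with $\tau(x_0)=nS^2/2$, so $\nabla\tau(x_0)=0$.

Following all geodesics from $x_0$, we find that $A=B_R(x_0)$ and $\tau=(R^2-d^2)/(2n)$, where $R=nS$ and $d=d(x_0,\cdot)$. Thus $d^2$ is smooth in $A$ with $\Delta d^2=2n$. By the equality case of Bishop's theorem, $A$ is a Euclidean ball. As $s\downarrow0$ these balls exhaust $M$. So $M$ is flat and simply connected.
\end{proof}

\section{Potential systems and the critical hyperbola}\label{sec:potential}

\subsection{The inequality at higher orders}

\begin{lemma}\label{lem:order}
For every $\lambda>0$ and every lower semicontinuous $g:M\to[0,\infty]$,
\begin{equation}\label{order}
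 \T(I_\lambda g)\ge I_\lambda\T g+\frac\lambda n\,I_{\lambda+2}g .
\end{equation}
\end{lemma}

\begin{proof}
Since $I_\lambda I_{\lambda'}=I_{\lambda+\lambda'}$, the inequalities for $\lambda$ and $\lambda'$ imply the one for $\lambda+\lambda'$. So let $0<\lambda<2$. By monotone convergence we may assume $0\not\equiv g\in C_c^\infty(M)$.

For $\mu>0$ put $R_\mu=(\mu-\Delta)^{-1}$ and $w=R_\mu g$. By the heat kernel bounds, $w$ decays exponentially. Away from $\supp g$, the function $w(x)\cos(\sqrt\mu\,t)$ is harmonic on $M\times\R$. The Cheng--Yau estimate thus gives $|\nabla w|\le C_\mu w$ outside a compact set. Hence $w_R=\phi_Rw$ satisfies
\[
 -\Delta w_R\ge g-\mu w_R-c_R,\qquad R^2c_R\to0\quad(R\to\infty).
\]
Proposition~\ref{prop:core} and \eqref{LapT} yield
\[
 (\mu-\Delta)\T w_R\ge\T g+\frac2n\,w_R-CR^2c_R .
\]
The function $\T w_R$ is continuous, compactly supported and at most $\T w$. Applying $R_\mu$ and letting $R\to\infty$, we get
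\[
 \T(R_\mu g)\ge R_\mu\T g+\frac2n\,R_\mu^2g .
\]
With $c_\lambda=\pi^{-1}\sin(\pi\lambda/2)$, we have the identities of positive kernels
\[
 c_\lambda\int_0^\infty\mu^{-\lambda/2}R_\mu\,d\mu=I_\lambda,\qquad
 c_\lambda\int_0^\infty\mu^{-\lambda/2}R_\mu^2\,d\mu=\frac\lambda2\,I_{\lambda+2}.
\]
Now \eqref{order} follows from the superadditivity given by \eqref{Tprob}.
\end{proof}

\subsection{Nonexistence and rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:potential}]
Put $f=u^q$, $g=v^p$ and $\lambda=\sigma-2$, and let $I_0$ be the identity. Since $u=I_2(I_\lambda g)$, we have $-\Delta u=I_\lambda g$ almost everywhere. As $I_\lambda g$ is lower semicontinuous, $-\Delta u\ge I_\lambda g$ everywhere. The same holds for $v$ and $f$.

Let $N_u=\frac{n-2}nu-\D u-\T(-\Delta u)$ be the deficit in \eqref{key}. Then $N_u\ge0$, and Lemma~\ref{lem:order} gives
\begin{equation}\label{keysigma}
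 \D u+I_\lambda\T g+N_u\le\frac{n-\sigma}{n}\,u .
\end{equation}

\smallskip
\noindent\emph{Source bounds.}
Put $\bar g=r^\sigma\langle g\rangle_{x,r}$ and $\bar f=r^\sigma\langle f\rangle_{x,r}$. By \eqref{kernel} and volume doubling, $u\ge c\bar g$ and $v\ge c\bar f$ in $B_r(x)$. Thus
\[
 \bar f\ge cr^\sigma\bar g^{\,q},\qquad\bar g\ge cr^\sigma\bar f^{\,p}.
\]
If $pq\le1$, this contradicts $\bar g\le Cu(x)$ as $r\to\infty$. So $pq>1$, and for all $x$ and $r$,
\begin{equation}\label{mass}
 \langle g\rangle_{x,r}\le Cr^{-\sigma-\alpha},\qquad
 \langle f\rangle_{x,r}\le Cr^{-\sigma-\beta}.
\end{equation}
In particular $\T g\le I_2g<\infty$ and $\T f\le I_2f<\infty$.

\smallskip
\noindent\emph{The subcritical case.}
Suppose $\gamma_\sigma>0$. We verify \eqref{eps} on an arbitrary ball, rescaled to radius one. Write $\mathcal E=\int_{B_3}e$, and let $0<\delta<1$. For $t\le1$ and $h\ge0$, doubling gives $\int_{B_2}\langle h\rangle_{y,t}\,dy\le C\int_{B_3}h$. Hence \eqref{kernel} and \eqref{mass} imply
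\begin{equation}\label{L1}
 \int_{B_2}(u+v+I_2f+I_2g)\le C|B_1| .
\end{equation}
They also give $I_2g(y)\le C\int_0^\delta t\langle g\rangle_{y,t}\,dt+C_\delta$. By Young's inequality, $v(y)\langle g\rangle_{y,t}\le e(y)+\langle e\rangle_{y,t}$. Arguing in the same way for $f$, we obtain
\begin{equation}\label{lower}
 \int_{B_2}(u\T f+v\T g)\le C\delta^2\mathcal E+C_\delta|B_1| .
\end{equation}

Next we move the cutoff across $I_\lambda$. If $\lambda>0$, symmetry of the kernel gives
\[
 \int\eta\,\T g\,(-\Delta v)-\int\eta f\,I_\lambda\T g
 =\iint\bigl(\eta(y)-\eta(x)\bigr)f(x)K_\lambda(x,y)\T g(y)\,dx\,dy .
\]
If $\lambda=0$, the left side is zero. Since $I_\lambda\T g\le u$ by \eqref{keysigma}, the pairs with $d(x,y)<\delta$ contribute at most $C\delta\int_{B_3}fu\le C\delta\mathcal E$. By \eqref{kernel}, \eqref{mass} and \eqref{L1}, the other pairs contribute at most
\[
 C\int_{B_2}\T g(y)\int_\delta^\infty t^{\lambda-1}\langle f\rangle_{y,t}\,dt\,dy\le C_\delta|B_1| .
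\]

Multiply \eqref{keysigma} by $\eta f$ and integrate. Apply the first part of Lemma~\ref{lem:loc} to $u$ and the second to $v$. With \eqref{lower}, this gives
\[
 \frac{E_u}{q+1}+\frac{E_v}{p+1}\le\frac{n-\sigma}{n}E_u
 +C\bigl(L^{-1}+\delta+L\delta^2\bigr)\mathcal E+C_{L,\delta}|B_1| .
\]
Choose $L$ large and then $\delta$ small. Together with the symmetric estimate, this proves \eqref{eps}. Lemma~\ref{lem:absorb} now gives
\[
 \int_{B_R(o)}e\le CR^{-\kappa}|B_R(o)|\le CR^{n-\kappa}\qquad\text{for all }R>0 .
\]
The right side tends to zero as $R\to\infty$, a contradiction.

\smallskip
\noindent\emph{The critical case.}
Suppose $\gamma_\sigma=0$ and $\int fu<\infty$. By symmetry of $I_\sigma$, we have $\int gv=\int fu$. In Lemma~\ref{lem:loc} take $\eta=\phi_R^2$, so that $Q\le CR^{-2}$. Let $R\to\infty$ and then $L\downarrow0$. Dominated convergence and Tonelli's theorem give
\[
 \int f\,\D u\ge\frac1{q+1}\int fu,\qquad
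 \int f\,I_\lambda\T g=\int\T g\,(-\Delta v)\ge\frac1{p+1}\int fu .
\]
Integrating \eqref{keysigma} against $f$, we find $\int fN_u\le-\gamma_\sigma\int fu=0$. So equality holds in \eqref{key} at some point, and Theorem~\ref{thm:torsion} shows that $M$ is isometric to $\R^n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
The functions $(-\Delta)^ju$ and $(-\Delta)^jv$, $0\le j<k$, are nonnegative and superharmonic, so \eqref{riesz} applies to each. Each of them, or a positive power of it, is the negative Laplacian of another one, and so has a finite Green potential. Since $I_21=\infty$ by \eqref{kernel}, all their infima are zero. Composing the representations gives \eqref{PS} with $\sigma=2k$, and Theorem~\ref{thm:potential} applies.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AFM} V.~Agostiniani, M.~Fogagnolo and L.~Mazzieri, \emph{Sharp geometric inequalities for closed hypersurfaces in manifolds with nonnegative Ricci curvature}, Invent. Math. \textbf{222} (2020), 1033--1101.

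\bibitem{CM} G.~Catino and D.~D.~Monticelli, \emph{Semilinear elliptic equations on manifolds with nonnegative Ricci curvature}, arXiv:2203.03345.

\bibitem{CC} J.~Cheeger and T.~H.~Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. (2) \textbf{144} (1996), 189--237.

\bibitem{CY} S.~Y.~Cheng and S.~T.~Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975), 333--354.

\bibitem{Co} T.~H.~Colding, \emph{New monotonicity formulas for Ricci curvature and applications. I}, Acta Math. \textbf{209} (2012), 229--263.

\bibitem{GS} B.~Gidas and J.~Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. \textbf{34} (1981), 525--598.

\bibitem{GHPY} Y.~Guo, Y.~Hu, S.~Peng and T.~Yuan, \emph{Classification of positive solutions to the critical Lane--Emden system}, arXiv:2610.27875.

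\bibitem{HSW} J.~He, L.~Sun and Y.~Wang, \emph{Optimal Liouville theorems for the Lane--Emden equation on Riemannian manifolds}, arXiv:2411.06956.

\bibitem{HLZ} H.~Hu, Z.~Long and W.~Zou, \emph{Weighted potential and Green systems with Dini coefficients and primitive growth}, arXiv:2610.26656.

\bibitem{KJ} M.-T.~Kohler-Jobin, \emph{Une m\'ethode de comparaison isop\'erim\'etrique de fonctionnelles de domaines de la physique math\'ematique. I}, Z. Angew. Math. Phys. \textbf{29} (1978), 757--766.

\bibitem{Le} P.~Le, \emph{The polyharmonic H\'enon--Lane--Emden conjecture}, arXiv:2611.02448.

\bibitem{LWZ} H.~Li, T.~Wu and X.~Zhou, \emph{Classification of solutions to a critical fourth-order equation on complete non-compact manifolds}, arXiv:2609.07657.

\bibitem{LLW} K.~Li, M.~Li and J.~Wei, \emph{On a new region for the Lane--Emden conjecture in higher dimensions}, preprint, 2025.

\bibitem{LY} P.~Li and S.~T.~Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.

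\bibitem{MWW} X.-N.~Ma, T.~Wu and W.~Wu, \emph{Liouville theorem of the subcritical biharmonic equation on complete manifolds}, arXiv:2508.14497.

\bibitem{MS} G.~Mancini and K.~Sandeep, \emph{On a semilinear elliptic equation in $\mathbb H^n$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{7} (2008), 635--671.

\bibitem{MW} L.~Mei and J.~Wei, \emph{A proof of the fractional Lane--Emden conjecture}, arXiv:2610.10188.

\bibitem{Mi} E.~Mitidieri, \emph{A Rellich type identity and applications}, Comm. Partial Differential Equations \textbf{18} (1993), 125--151.

\bibitem{OAI} OpenAI, \emph{The subcritical H\'enon--Lane--Emden conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem{PQS} P.~Pol\'a\v cik, P.~Quittner and Ph.~Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. I}, Duke Math. J. \textbf{139} (2007), 555--579.

\bibitem{Re} R.~C.~Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. \textbf{26} (1977), 459--472.

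\bibitem{SZ96} J.~Serrin and H.~Zou, \emph{Non-existence of positive solutions of Lane--Emden systems}, Differential Integral Equations \textbf{9} (1996), 635--653.

\bibitem{SZ98} J.~Serrin and H.~Zou, \emph{Existence of positive solutions of the Lane--Emden system}, Atti Sem. Mat. Fis. Univ. Modena \textbf{46} (1998), suppl., 369--380.

\bibitem{Si} L.~Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations \textbf{5} (1997), 391--407.

\bibitem{So} Ph.~Souplet, \emph{The proof of the Lane--Emden conjecture in four space dimensions}, Adv. Math. \textbf{221} (2009), 1409--1427.

\bibitem{We} H.~F.~Weinberger, \emph{Remark on the preceding paper of Serrin}, Arch. Rational Mech. Anal. \textbf{43} (1971), 319--320.

\end{thebibliography}
\end{document}
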